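\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\Y}{\mathcal Y}
\newcommand{\En}{\mathcal E}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{The collapse transition for spread-out\\ interacting self-avoiding walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that self-avoiding walk with contact attraction has both an
extended and a collapsed phase, for the spread-out model on $\ZZ^d$ with
$d\ge7$. At any attraction below Flory's theta point the walk is diffusive
once the range is large. At strong attraction the partition function has a
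surface correction, and a positive fraction of an $N$-step walk lies in a
cube of side $N^{1/d}$.

The extended phase is treated by a lace expansion whose bootstrap includes
the Green's function conditioned on an arbitrary past. The collapsed phase
is treated by a contour argument, valid for $d\ge3$.
\end{abstract}

\section{Introduction}

A long polymer whose monomers attract each other is expected to be an
extended coil when the attraction is weak and a compact globule when it is
strong~\cite{Flory}. The standard lattice model is the \emph{interacting
self-avoiding walk}, which is rewarded for each contact it makes with
itself. It is a long-standing conjecture that this model has a collapse
transition; see~\cite[Chapter~6]{dH}. Proofs exist for partially directed
and prudent walks in the plane~\cite{CNP,PT}, and for a related model on the
complete graph~\cite{BaS}. In this paper we prove that both phases occur for
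the undirected walk on $\ZZ^d$, $d\ge7$, when steps and contacts have a
large but fixed range $L$.

Let $\Omega=(2L+1)^d-1$ be the number of possible steps. Give an $N$-step
self-avoiding walk a factor $1/\Omega$ for each step and $e^{\theta/\Omega}$
for each contact, and let $Z_N$ be the total weight. Section~\ref{sec:walks}
contains the full definition.

\begin{theorem}\label{thm:intro}
Let $d\ge7$ and $\bar\theta\in[0,1)$, and let $L$ be sufficiently large.
\begin{enumerate}
\item[(i)] For $0\le\theta\le\bar\theta$ there are $\alpha,\mu>0$ with
$Z_N\sim\alpha\mu^N$, and the walk is diffusive.
\item[(ii)] For all sufficiently large $\theta$ there is $\mu>0$ such that
$-\log(Z_N\mu^{-N})$ is of order $N^{1-1/d}$. With probability tending to
one, a positive fraction of the walk lies in a cube of side $N^{1/d}$.
\end{enumerate}
\end{theorem}

The value $\theta=1$ is the theta point of Flory's theory. It is where the
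coil ceases to be dilute: we show that the number of contacts per monomer is
bounded uniformly in $L$ for $\theta<1$, and is of order $\Omega$ for
$\theta>1$. The form of $Z_N$ in (ii) was predicted by Owczarek, Prellberg
and Brak~\cite{OPB}. We do not prove collapse for every $\theta>1$,
uniqueness of the transition, or non-analyticity of $\mu$. Part (i) should
also hold for $d=5,6$, and both parts should have nearest-neighbour
analogues, but our proofs do not cover these cases.

Classical lace expansion estimates~\cite{BrSp,HS} discard the interaction
between subwalks, which is legitimate only for a repulsive interaction.
Brydges, Helmuth and Holmes~\cite{BHH} showed that less is needed. They
expand a function of time intervals and sum the subwalks from last to first,
so that it suffices to bound the Green's function \emph{conditioned on the
past}, uniformly in that past. For their spin models this bound comes from
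Griffiths' inequality. We use the same scheme, in discrete time. No such
inequality is available to us, so we prove the uniform bound by applying the
expansion in the presence of an arbitrary past. Precise statements are in
Section~\ref{sec:main}.

\section{Walks and their pasts}\label{sec:walks}

\subsection{The model}

Write $x\sim y$ if $0<\|x-y\|_\infty\le L$, and put
$D(x)=\Omega^{-1}\1_{x\sim0}$. A \emph{walk} of length $|\omega|=n$ is a
sequence $\omega_0\sim\omega_1\sim\dots\sim\omega_n$. Its number of
\emph{contacts} and its weight are
\[
I(\omega)=\#\{(s,t):s+2\le t,\ \omega_s\sim\omega_t\},\qquad
W(\omega)=\Omega^{-n}e^{\kappa I(\omega)}\1_{\omega\text{ is self-avoiding}},
\]
where $\kappa=\theta/\Omega\ge0$. Let $Z_N$ be the total weight of $N$-step
walks from $0$, and let $\EE_N$ be expectation under $W/Z_N$. Let $z_c$ be
the radius of convergence of $\chi(z)=\sum_NZ_Nz^N$. It is finite because
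$Z_N\ge\Omega^{-N}$.

\subsection{The weight of a past}

For $B\subset\ZZ^d$ define
\[
\rho_B=D*\1_B,\qquad \lambda_B=\1_{B^c}\,e^{\theta\rho_B}.
\]
Then $\lambda_B\lambda_{B'}=\lambda_{B\cup B'}$ for disjoint $B,B'$. For
$\theta\le1$ we have
\begin{equation}\label{lam}
0\le\lambda_B\le e,\qquad|\lambda_B-1|\le\1_B+e\rho_B .
\end{equation}
If $\omega$ is $\omega'$ followed by $\omega''$, and $P$ is the set of
vertices of $\omega'$ before its last time, then
\begin{equation}\label{concat}
W(\omega)=W(\omega')W(\omega'')\prod_{t\ge1}\lambda_P(\omega''_t).
\end{equation}

\begin{lemma}\label{lem:mass}
Let $\theta\le1$. For all $B,x,n$, the sum of
$W(\omega)\prod_{t=0}^n\lambda_B(\omega_t)$ over $n$-step walks from $x$ is
at most $e$. In particular $Z_N\le e$ and $z_c\ge1$.
\end{lemma}

\begin{proof}
Given the walk up to time $t$, let $\rho$ be the fraction of the neighbours
of $\omega_t$ that lie in $B\cup\{\omega_0,\dots,\omega_{t-1}\}$. The
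attraction of $\omega_t$ to this set contributes at most $e^{\theta\rho}$,
and the sum over the next step contributes $1-\rho$. The product is at most
one. The final vertex contributes at most $e$.
\end{proof}

\subsection{Notation}

In Sections~\ref{sec:overview}--\ref{sec:asym} we assume $d\ge7$ and
$\theta\le\bar\theta<1$. There, constants $c,C>0$ depend only on $d$ and
$\bar\theta$, and
\[
a=d-\tfrac94,\qquad z_0=\tfrac12(1+\bar\theta),\qquad
\br x=(1+|x|^2/L^2)^{1/2},\qquad k_p(x)=\Omega^{-1}\br x^{-p}.
\]
Note that $a<d-2$ and $2a>d+2$. We write $\delta$ for the Kronecker delta,
and identify a function $k$ with the kernel $k(x-y)$. We often use
\[
D\le Ck_p,\qquad ck_p\le D*k_p\le Ck_p,\qquad
k_p*k_q\le Ck_q\quad(p>d,\ p\ge q>0).
\]
The last bound is~\cite[Proposition~1.7(i)]{HHS} on the scale $L$.

\section{The Green's function}

The \emph{Green's function with past $B$}, and its version with unweighted
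endpoints, are
\begin{align*}
G_B(x,y)&=\sum_{\omega:x\to y}z^{|\omega|}W(\omega)
\prod_{0\le t\le|\omega|}\lambda_B(\omega_t),\\
H_B(x,y)&=\sum_{\omega:x\to y,\ |\omega|\ge1}z^{|\omega|}W(\omega)
\prod_{0<t<|\omega|}\lambda_B(\omega_t).
\end{align*}
Both are symmetric, and $G_B$ vanishes unless $x,y\notin B$. The analogue
$G_B\le G_\emptyset$ of the hypothesis in~\cite{BHH} is false for
$\theta>0$, since $G_B(x,x)>1$ at points outside $B$ and adjacent to it. A
vertex has at most $\Omega$ contacts, so for $\theta\le1$ deleting the two
endpoints of a walk gives
\begin{equation}\label{GH}
G_B\le e\delta+e^2H_B,\qquad H_B\le zD+e^2z^2DG_BD .
\end{equation}

\subsection{Main results}\label{sec:main}

Theorem~\ref{thm:intro} is contained in the first and third of the following
results.

\begin{theorem}\label{thm:ext}
Let $d\ge7$ and $\bar\theta<1$. There are $L_0$ and $C$ such that, for
$L\ge L_0$ and $0\le\theta\le\bar\theta$, there exist $\alpha,\mu,\sigma>0$
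with
\[
Z_N\sim\alpha\mu^N,\qquad \EE_N|\omega_N|^2\sim\sigma^2N,\qquad
\EE_Ne^{ik\cdot\omega_N/\sqrt N}\to e^{-\sigma^2|k|^2/2d}
\quad(k\in\mathbb R^d).
\]
Moreover $|\mu-1|\le C/\Omega$ and $\limsup_N N^{-1}\EE_NI\le C$.
\end{theorem}

\begin{theorem}\label{thm:FH}
Let $d\ge1$ and $\theta>1$. Then
\[
\liminf_{L\to\infty}\liminf_{N\to\infty}\frac{\log Z_N}N\ge
\varphi(\theta):=\sup_{0<\rho<1}
\Big\{\frac{\theta\rho}2+\frac1\rho\int_0^\rho\log(1-s)\,ds\Big\}>0 .
\]
For large $L$, the probability that $I\ge\varphi(\theta)\Omega N/2\theta$
tends to one as $N\to\infty$.
\end{theorem}

\begin{theorem}\label{thm:col}
Let $d\ge3$, $L\ge L_1(d)$ and $\theta\ge\theta_1(d,L)$. There are
$\mu,c,C>0$ such that, for all $N\ge1$,
\[
e^{-CN^{1-1/d}}\le Z_N\mu^{-N}\le Ce^{-cN^{1-1/d}} .
\]
With probability at least $1-Ce^{-N^{1-1/d}}$, some cube of side
$\lceil N^{1/d}\rceil$ contains at least $cN$ vertices of the walk.
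\end{theorem}

\subsection{Related results}

The closest work on the extended phase concerns sufficiently weak
attraction. Ueltschi~\cite{U} proved diffusive behaviour for $d\ge5$ and a
class of step distributions of unbounded range. The observation that
exclusion can compensate attraction after a sum over one step is his.
Hammond and Helmuth~\cite{HH} treated spread-out walks in $d\ge5$ with a weak
attraction between adjacent edges, using path transformations to obtain an
averaged form of repulsion. Bauerschmidt, Slade and Wallace~\cite{BSW}
treated weakly self-avoiding walk with small attraction in $d=4$. None of
these results reaches the theta point or concerns collapse. The recent
general method of~\cite{DMPS} assumes a finite-difference inequality which,
for self-avoiding walk, is a consequence of repulsion.

Van der Hofstad and Klenke~\cite{HK} found a transition to a localised phase
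for a softly repulsive walk. In that phase the walk piles up on boundedly
many sites, which self-avoidance forbids. We know of no earlier proof of a
collapsed phase for an undirected self-avoiding walk on $\ZZ^d$ that is not
subject to a constraint such as prudence.

\section{Infrared bound and overview}\label{sec:overview}

Theorem~\ref{thm:ext} rests on a bound for the nondecreasing function
\[
F(z)=\sup_{B\subset\ZZ^d}\ \sup_{x,y}\frac{H_B(x,y)}{k_a(x-y)} .
\]

\begin{theorem}\label{thm:irb}
There is $K_0=K_0(d,\bar\theta)$ such that, for large $L$, $F(z_c)\le K_0$
and $\chi(z)\uparrow\infty$ as $z\uparrow z_c$.
\end{theorem}

The proof is a bootstrap of the kind introduced in~\cite{Slade}.

\paragraph{Step one.} Assume $F(z)\le K$. The lace expansion then gives an
inverse $T_A$ of $G_A$ for every past $A$.

\paragraph{Step two.} Apply $T_A$ to a slowly varying superharmonic
function. To leading order $A$ acts as a killing rate $(1-\theta)\rho_A$.
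The expansion adds a small correction which can have the wrong sign, and
which is present even where $\rho_A=0$. We show that, once $G_A$ is applied,
this correction is dominated by the killing. The outcome of the first two
steps is the following lemma.

\begin{lemma}[Proof in Section~\ref{sec:improve}]\label{lem:improve}
There is $K_0=K_0(d,\bar\theta)$ with the following property. Let $K>0$,
$L\ge L_0(K)$, $z\in[z_0,z_c)$ and $F(z)\le K$. Then, for all $B$,
\begin{equation}\label{improved}
F(z)\le K_0,\qquad H_Bk_a\le K_0\chi(z)\,k_a .
\end{equation}
\end{lemma}

\paragraph{Step three.} The second bound in \eqref{improved} allows $z$ to
be increased.

\begin{lemma}\label{lem:extend}
If \eqref{improved} holds at $z$, and $z'=(1+\eta)z$ with
$0<\eta\le c/\chi(z)$, then $F(z')\le2K_0$ and $\chi(z')<\infty$.
\end{lemma}

\begin{proof}
Write $(1+\eta)^n=(1+\eta)\sum_{J\subset\{1,\dots,n-1\}}\eta^{|J|}$, and cut
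a walk contributing to $H_B(x,y)$ at the times in $J$. By \eqref{concat},
the interior vertices of a piece carry $\lambda_B\lambda_P$, where $P$ is
the set of vertices preceding the piece. Since $P\cap B\subset\{x\}$,
replacing this by $\lambda_{B\cup P}$ costs at most a factor $e$ for the
whole piece. Its last vertex costs at most $e^2$. Thus, given the earlier
pieces, the sum over a piece is at most $e^3H_{B\cup P}$. Summing from the
last piece to the first gives
\[
F(z')\le(1+\eta)K_0\Big(1+e^3\sum_{j\ge1}(e^3K_0\chi(z)\eta)^j\Big)\le2K_0 .
\]
Divide the second bound in \eqref{improved} by $k_a(x-y)$ and let
$y\to\infty$. Fatou's lemma gives $\sum_vH_B(x,v)\le K_0\chi(z)$, and the
same cutting argument then gives $\chi(z')<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irb}]
By Lemma~\ref{lem:mass} and \eqref{GH}, at $z_0$ we have
$H_B(x,y)\le C\Omega^{-1}z_0^{\|x-y\|_\infty/L}$. So we may assume
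$F(z_0)\le K_0$. Take $K=2K_0$, and let $z_1$ be the supremum of the
$z\in[z_0,z_c)$ with $F(z)\le K_0$. Monotone convergence gives
$F(z_1)\le K_0$. If $z_1<z_c$, the two lemmas give $F(z')\le2K_0$, and then
$F(z')\le K_0$, for some $z'\in(z_1,z_c)$. Hence $z_1=z_c$.
Lemma~\ref{lem:extend} also gives $z_c-z\ge cz/\chi(z)$, so $\chi$ diverges.
\end{proof}

Sections~\ref{sec:intervals} and~\ref{sec:terms} carry out step one,
Section~\ref{sec:improve} carries out step two, and Section~\ref{sec:asym}
proves Theorem~\ref{thm:ext}. Sections~\ref{sec:FH} and~\ref{sec:col} prove
the other two theorems and can be read independently.

\section{Functions on a set of intervals}\label{sec:intervals}

For a walk of length $n\ge1$, not necessarily self-avoiding, let
$\Y_{s,t}=\Omega^{t-s}W(\omega_s,\dots,\omega_t)$. For $u<v\le n$ and
$P=\{\omega_u,\dots,\omega_{v-1}\}$, telescoping the product in
\eqref{concat} gives
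\begin{equation}\label{step}
\Y_{u,n}=\Y_{u,v}\Y_{v,n}+\Y_{u,v}\sum_{t=v+1}^n
(\lambda_P(\omega_t)-1)\prod_{v<s<t}\lambda_P(\omega_s)\;\Y_{v,n}.
\end{equation}
This is the discrete form of the identity that generates the expansion
in~\cite[Section~5]{BHH}. Start with $(u,v)=(0,1)$, and apply \eqref{step}
again to the last factor $\Y_{v,n}$, with $(v,t)$ in place of $(u,v)$.
Iteration yields
\begin{equation}\label{expansion}
\Y_{0,n}=\Y_{1,n}+\sum_{m\ge1}\ \sum_{1<t_1<\dots<t_m\le n}
J(\omega,\mathbf t)\,\Y_{t_m,n}.
\end{equation}
Here $t_{-1}=0$, $t_0=1$, $P_j=\{\omega_s:t_{j-1}\le s<t_j\}$, and
\[
J(\omega,\mathbf t)=\prod_{j=1}^m\Big[\Y_{t_{j-1},t_j}\,
(\lambda_{P_{j-1}}(\omega_{t_j})-1)
\prod_{t_{j-1}<s<t_j}\lambda_{P_{j-1}}(\omega_s)\Big].
\]
A \emph{lace walk} is a pair $(\omega,\mathbf t)$ with $|\omega|=t_m$. For
$A\subset\ZZ^d$ define
\begin{equation}\label{Pi}
\Pi_A(x,y)=\sum_{(\omega,\mathbf t):\,x\to y}(z/\Omega)^{t_m}
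J(\omega,\mathbf t)\prod_{0<s<t_m}\lambda_A(\omega_s),
\end{equation}
and let $\Pi=\Pi_\emptyset$. The kernel $\Pi$ is invariant under all lattice
symmetries.

\section{The terms of the lace expansion}\label{sec:terms}

Let $\bar\Pi_A$ be \eqref{Pi} with $|J|$ in place of $J$. We also need a sum
with a marked vertex:
\[
\Pi_A^\bullet(x,v)=\sum_{(\omega,\mathbf t):\,\omega_0=x}(z/\Omega)^{t_m}
|J(\omega,\mathbf t)|\sum_{0<t<t_m}\1_{\omega_t=v}
\prod_{0<s<t}\lambda_A(\omega_s).
\]

\begin{proposition}\label{prop:Pi}
Suppose $F(z)\le K$ and $L\ge L_0(K)$. There is $\eps=C_K/\Omega$ such that,
for all $A$ and $x\notin A$,
\[
\bar\Pi_A(x,y)\le\eps(\delta+k_{3a})(x-y),\qquad
\Pi^\bullet_A(x,v)\le\eps(\delta+k_{2a})(x-v).
\]
\end{proposition}

\begin{proof}
Since $H_\emptyset\ge zD$ we have $z\le CK$. Fix $m$ and write
$x_j=\omega_{t_j}$.

\emph{Summing the subwalks.} By \eqref{lam},
\[
|\lambda_{P_{j-1}}(x_j)-1|\le\sum_{p_{j-1}\in P_{j-1}}r(x_j-p_{j-1}),
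\qquad r=\delta+eD .
\]
Here $p_0=x$. Cut the walk at the times $t_j$, at the times of
$p_1,\dots,p_{m-1}$, and at the mark if there is one. Consider a piece
within $[t_{j-1},t_j]$. By \eqref{concat} its interior vertices carry
$\lambda_{P_{j-1}}$ and $\lambda_{P'}$, where $P'$ is the part of $P_j$
preceding the piece. They also carry $\lambda_A$, unless the piece comes
after the mark. The sets involved are disjoint whenever the earlier pieces
have nonzero weight. So the factors combine to a single $\lambda_B$, with
$B$ determined by the earlier pieces. The last vertex costs at most $e^3$.

Fix the cut points and sum the pieces from last to first. A piece of
positive length gives at most $e^3Kk_a$, whatever $B$ is. The pieces ending
at $x_1,\dots,x_m$ have positive length. The others are bounded by a
multiple of $g=\delta+k_a$. Without a mark we obtain $C_K^m$ times
\[
D(x_0-p_0)\prod_{j=1}^{m-1}g(p_j-x_{j-1})\,k_a(x_j-p_j)\cdot
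k_a(x_m-x_{m-1})\prod_{j=1}^mr(x_j-p_{j-1}).
\]
A mark at $v$ replaces one line $g$ by two lines $g,g$, or one line $k_a$ by
$g,k_a$, meeting at $v$. There are at most $2m$ choices for this line.

\emph{Passing to cells.} The lines $D,r,g$ form a tree rooted at $p_0$ that
contains every point. Partition $\ZZ^d$ into cubic cells of side $L$,
labelled by $\ZZ^d$, and put $w(i)=(1+|i|)^{-a}$. Fix the cell of each
point. Each of the $m$ lines $k_a$ is at most $C\Omega^{-1}w$, evaluated at
the difference of labels. Sum over the positions, leaves first. Each $g$
gives at most $Cw$. Each $D$ or $r$ gives at most $C$, and forces its two
labels to be at bounded distance.

If the position of $x_m$, or of $v$, is prescribed and differs from $x$, we
gain a further factor $Cm/\Omega$. Indeed, on the tree path to that point
take the last line with distinct ends. Its far end is prescribed, and away
from the origin $g\le C\Omega^{-1}w$ and $D,r\le C\Omega^{-1}$.

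\emph{Summing the cells.} At a cost $C^m$, identify the label of $x_j$ with
that of $p_{j-1}$, where $p_{-1}=p_0$. For $m\ge2$ what remains is a graph
$\Gamma_m$ on $p_0,\dots,p_{m-1}$ with a factor $w$ for each line. It has
the lines $p_jp_{j+1}$ and $p_jp_{j+2}$, and one extra copy of each of
$p_0p_1$ and $p_{m-2}p_{m-1}$. As $2a>d$, we have $w^2*w\le Cw$ and
$w^2*w^2\le Cw^2$. By Cauchy--Schwarz, therefore,
\[
\sum_iw(i)^2w(i-j_1)w(i-j_2)\le Cw(j_1)w(j_2).
\]
For $m\ge3$ these bounds give two reductions. If the double line $p_0p_1$ is
unmarked, we can sum over $p_1$ and merge it into $p_0$. If the double line
$p_{m-2}p_{m-1}$ is unmarked, we can sum over $p_{m-1}$ and merge it into
$p_{m-2}$. Either reduction costs a constant and leaves $\Gamma_{m-1}$.

For $\bar\Pi_A$ we use the first reduction until we reach $\Gamma_2$, a
triple line, which gives $w^3$. For $\Pi_A^\bullet$ one of the two
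reductions is always available. We reach $\Gamma_2$ with one line marked,
which gives $w\cdot(w^2*w)\le Cw^2$. For $m=1$ the labels of $x$ and $y$ are
at bounded distance, and a mark gives $w^2$ directly. The $m$th terms are
thus at most $m^2(C_K/\Omega)^m$ times the claimed kernels. Sum over $m$.
\end{proof}

Under the same hypotheses define, on $A^c$,
\[
T_A=\lambda_A^{-1}-zD-\Pi_A,\qquad\text{and let }T=T_\emptyset .
\]
Multiply \eqref{expansion} by $(z/\Omega)^n\prod_t\lambda_A(\omega_t)$ and
sum over walks. The sums converge absolutely and give $T_AG_A=1$. Since
$G_A$ is symmetric, also $G_AT_A^t=1$. The rows of $T_A$ are summable and
$G_A$ is bounded, so $T_A=T_AG_AT_A^t=T_A^t$. Thus $G_AT_A=1$. Using $2a>d$
for absolute convergence, we get
\begin{equation}\label{inverse}
G_A(T_A\phi)=\phi\ \text{ on }A^c,\qquad
\text{whenever }|\phi(x)|\le C\br x^{-a}.
\end{equation}
For $z<z_c$, summing $TG_\emptyset=1$ gives
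\begin{equation}\label{chi}
1-z-\hat\Pi=\chi^{-1}>0,\qquad\hat\Pi:=\sum_x\Pi(0,x).
\end{equation}
In particular $z\le2$ when $L$ is large.

\section{Improvement of the bound}\label{sec:improve}

We assume the hypotheses of Lemma~\ref{lem:improve}. Constants do not depend
on $K$, which enters only through $\eps$. We take $L$ so large that $\eps$
is as small as required.

\subsection{Test functions}

Let
\[
u(x)=(M^2+|x|^2/L^2)^{-a/2},\qquad f(x)=\br x^{-a-2},\qquad
\Theta=k_{2a-2}.
\]

\begin{lemma}\label{lem:test}
There are $M$ and an integer $j_0$, depending only on $d,\bar\theta$, such
that $z_0u(x')\ge(\bar\theta+c)u(x)$ for $x'\sim x$, and
\[
Tu\ge\chi^{-1}u+cf,\qquad
-T\Theta\ge ck_{2a}-CD^{*j_0}-\chi^{-1}\Theta .
\]
\end{lemma}

\begin{proof}
The first claim holds for large $M$, since $u(x')/u(x)=1+O(1/M)$. On
$\mathbb R^d$,
\[
\Delta(M^2+|y|^2)^{-b/2}
=b\,(M^2+|y|^2)^{-b/2-2}\big((b+2-d)|y|^2-dM^2\big),
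\]
and the fourth derivatives are $O((M^2+|y|^2)^{-b/2-2})$ uniformly in
$M\ge1$. Apply Taylor's theorem, using the symmetry of $D$ and
$\sum_xx_1^2D(x)\ge L^2/3$. As $a<d-2$, we get $(1-D)u\ge cf$ for large $M$,
which we now fix. As $2a-2>d-2$, we get $(D-1)\Theta\ge ck_{2a}$ for
$|x|\ge CL$. On $|x|\le CL$ we have $D^{*j_0}\ge c/\Omega$ for a suitable
$j_0$. Hence $(D-1)\Theta\ge ck_{2a}-CD^{*j_0}$ everywhere.

By \eqref{chi}, $T=\chi^{-1}+z(1-D)-(\Pi-\hat\Pi)$. It remains to show that
\[
|(\Pi-\hat\Pi)u|\le C\eps f,\qquad|(\Pi-\hat\Pi)\Theta|\le C\eps k_{2a}.
\]
Let $\phi$ be $u$ or $\Omega\Theta$, with decay exponent $b=a$ or $b=2a-2$.
In $\sum_y\Pi(0,y)(\phi(x+y)-\phi(x))$, the terms with $|y|\le|x|/2$ give
$O(\eps\br x^{-b-2})$. This follows from symmetry, Taylor's theorem and
$3a>d+2$. The terms with $|x+y|\le|x|/2$ give
$O(\eps\br x^{-3a+(d-b)_+})$, and the others give
$O(\eps\br x^{d-3a-b})$. Both are $O(\eps\br x^{-b-2})$.
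\end{proof}

\subsection{The effect of the past}

Fix $A$, and write
\[
\rho=\rho_A,\qquad q=\rho u,\qquad\Psi=q+k_{2a}*q+f,\qquad
R\phi=T_A\phi-T\phi\ \text{ on }A^c .
\]

\begin{lemma}\label{lem:past}
On $A^c$ we have $Ru\ge cq-C\eps\Psi$. If $|\phi|\le u$, then
$|R\phi|\le Cq+C\eps\Psi$.
\end{lemma}

\begin{proof}
By definition
\[
R\phi=-(1-e^{-\theta\rho})\phi+zD(\1_A\phi)-(\Pi_A\1_{A^c}-\Pi)\phi .
\]
The first two terms are $O(q)$. For $\phi=u$ their sum is at least
$-\theta q+(\bar\theta+c)q\ge cq$, by Lemma~\ref{lem:test}. We must show
that the last term is $O(\eps\Psi)$.

For a lace walk of length $n$, the difference
$\1_{A^c}(\omega_n)\prod_{0<s<n}\lambda_A(\omega_s)-1$ equals
\[
\sum_{0<t<n}(\lambda_A(\omega_t)-1)\prod_{0<s<t}\lambda_A(\omega_s)
-\1_A(\omega_n)\prod_{0<s<n}\lambda_A(\omega_s).
\]
By \eqref{lam} and Proposition~\ref{prop:Pi}, for $x\notin A$,
\begin{align*}
\sum_y|\Pi_A\1_{A^c}-\Pi|(x,y)
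&\le C\eps\,(\delta+k_{2a})*(\1_A+\rho)(x)\\
&\le C\eps\,(\rho+k_{2a}*\rho)(x).
\end{align*}
The second inequality uses $\1_A(x)=0$ and $k_{2a}\le Ck_{2a}*D$.

We use this bound for $|y|\ge|x|/2$, where $u(y)\le Cu(x)$. For $|y|<|x|/2$
we bound $\Pi_A$ and $\Pi$ separately, which gives
$C\eps\br x^{d-4a}\le C\eps f(x)$. Finally,
$u\cdot(k_{2a}*\rho)\le C(k_{2a}*q+f)$. Indeed, $u(x)\le Cu(v)$ for
$|v|\le2|x|$, while
$\sum_{|v|>2|x|}k_{2a}(x-v)\le C\br x^{d-2a}\le C\br x^{-2}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:improve}}

Fix $x\notin A$, and evaluate at $x$ the nonnegative quantities
\[
X=G_Aq,\qquad Y=G_A(k_{2a}*q),\qquad V=G_A(f+\chi^{-1}u).
\]
They are finite because $F(z)\le K$ and $2a>d$. Put $S=X+Y+V$. By
\eqref{inverse}, the two preceding lemmas and the positivity of $G_A$,
\begin{equation}\label{first}
u(x)=G_A(Tu+Ru)(x)\ge c(X+V)-C\eps S .
\end{equation}
We need to control $Y$. If $0\le\phi\le Cu$, then \eqref{inverse} and
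Lemma~\ref{lem:past} give
\begin{equation}\label{transfer}
G_A(-T\phi)(x)=-\phi(x)+G_A(R\phi)(x)\le CX+C\eps S .
\end{equation}
First take $\phi=D^{*j}*q$ with $j<j_0$, and write $X_j=G_A\phi(x)$. We have
$zD\phi=\phi-\Pi\phi-T\phi$ and $|\Pi\phi|\le C\eps\Psi$. Hence
$z_0X_{j+1}\le X_j+CX+C\eps S$, and by induction $X_{j_0}\le CX+C\eps S$.

Next take $\phi=\Theta*q$, which is at most $Cu$ because $2a-2>d$. By
Lemma~\ref{lem:test},
\[
c\,k_{2a}*q\le-T\phi+CD^{*j_0}*q+C\chi^{-1}u .
\]
Apply $G_A$ and use \eqref{transfer} to get $Y\le C(X+V)+C\eps S$. For small
$\eps$ this gives $S\le C(X+V)$, and then \eqref{first} gives $V\le Cu(x)$.

The set $A$ was arbitrary, so the same holds for all translates of $u$ and
$f$. Since $D\le C\Omega^{-1}f$, we conclude that $G_AD\le Ck_a$ and
$G_Ak_a\le C\chi k_a$. Together with \eqref{GH}, $z\le2$ and $\chi\ge1$,
this proves \eqref{improved}.\qed

\section{Proof of asymptotic behaviour}\label{sec:asym}

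\begin{proof}[Proof of Theorem~\ref{thm:ext}]
By Theorem~\ref{thm:irb}, Proposition~\ref{prop:Pi} applies at $z_c$ with
$\eps=C/\Omega$. Let $\pi_n(x)$ be the contribution of walks of length $n$
to $\Pi(0,x)$ at $z_c$. Summing the two bounds of that proposition gives
\[
\sum_{n,x}(n+|x|^2/L^2)\,|\pi_n(x)|\le C/\Omega .
\]
Letting $z\uparrow z_c$ in \eqref{chi} gives $z_c+\sum_{n,x}\pi_n(x)=1$. Put
$\mu=1/z_c$, so that $|\mu-1|\le C/\Omega$.

Let $b_n=\pi_n+\1_{n=1}z_cD$ and
$B_k(s)=\sum_{n,x}b_n(x)e^{ik\cdot x}s^n$. By \eqref{expansion}, as formal
power series,
\[
\sum_Ns^Nz_c^NZ_N\,\EE_Ne^{ik\cdot\omega_N}=\frac1{1-B_k(s)} .
\]
We work in the Banach algebra of power series with summable coefficients.
Since $B_0(1)=1$, we have $1-B_0(s)=(1-s)Q(s)$, where the $n$th coefficient
of $Q$ is $\sum_{j>n}\sum_xb_j(x)$. Thus $\|Q-1\|\le C/\Omega$, and $Q$ is
invertible. Therefore $z_c^NZ_N\to\alpha:=1/Q(1)$.

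The series $U(s)=\sum_{n,x}|x|^2b_n(x)s^n$ lies in the algebra, and $U(1)>0$
for large $L$. The generating function of $z_c^NZ_N\EE_N|\omega_N|^2$ is
$UQ^{-2}(1-s)^{-2}$. Hence $\EE_N|\omega_N|^2\sim\sigma^2N$ with
$\sigma^2=U(1)/Q(1)$.

By symmetry and dominated convergence, $R_N=N(B_0-B_{k/\sqrt N})$ converges
in norm to $|k|^2U/2d$. Expand
\[
\frac1{1-B_{k/\sqrt N}}
=\sum_{j\ge0}\frac{N^{-j}(-R_N)^j}{Q^{j+1}(1-s)^{j+1}} .
\]
The coefficient of $s^N$ in the $j$th term tends to
$\alpha(-\sigma^2|k|^2/2d)^j/j!$. It vanishes for $j>N$, because $R_N$ has
no constant term. For $j\le N$ it is bounded by
$C_1^{j+1}N^{-j}\binom{N+j}j\le(2C_1)^{j+1}/j!$, with $C_1$ independent of
$N$ and $j$. Dominated convergence gives the Gaussian limit.

Finally, $\log Z_N$ is convex in $\theta$, with derivative $\EE_NI/\Omega$.
By Lemma~\ref{lem:mass} at $\theta=1$, we get
$(1-\theta)\EE_NI/\Omega\le1-\log Z_N$. The bound on $\mu$ now gives
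$\limsup N^{-1}\EE_NI\le C$.
\end{proof}

\section{Beyond the theta point}\label{sec:FH}

\begin{proof}[Proof of Theorem~\ref{thm:FH}]
The expression defining $\varphi$ is $(\theta-1)\rho/2+O(\rho^2)$, so
$\varphi>0$. Fix $\rho\in(0,1)$ and integers $k\ge2$ and $M>2dk$. In this
proof $o(1)$ refers to $L\to\infty$.

Partition $\ZZ^d$ into cells of side $\lfloor L/k\rfloor$, each with $n$
vertices. Call two cells \emph{linked} if their labels differ by at most
$k-1$ in each coordinate. Distinct vertices in linked cells are adjacent. A
cell is linked to $\Delta=(2k-1)^d$ cells, itself included, and
$n\Delta/\Omega\to(1-1/2k)^d$.

On a cube of $M^d$ cells, consider the Markov chain that picks a uniform
linked cell and moves there unless it lies outside the cube. This chain is
irreducible and aperiodic, with uniform stationary law. Outside a fraction
$\eta=2dk/M$ of the cells, all its transition probabilities equal
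$1/\Delta$. Run it from a given cell through
$\tau=\lfloor\rho nM^d\rfloor$ positions. With probability bounded below as
$L\to\infty$, it ends in a given cell and visits every cell $(\rho+o(1))n$
times. So there are at least $\Delta^{(1-\eta-o(1))\tau}$ such sequences of
cells.

Choose the vertices in each cell without replacement. Each sequence is then
realised by
\[
\exp\Big[\tau\Big(\log n+\frac1\rho\int_0^\rho\log(1-s)\,ds+o(1)\Big)\Big]
\]
self-avoiding walks. Each has at least
$\frac12(1-\eta-o(1))\rho n\Delta\tau$ contacts.

Concatenate such walks along a row of cubes, choosing the last cell of each
to be linked to the first cell of the next. Add a straight tail of at most
$\tau$ steps to reach length $N$. This gives
\begin{multline*}
\liminf_N\frac{\log Z_N}N\ge\log\frac{n\Delta}\Omega-\eta\log\Delta
+\frac1\rho\int_0^\rho\log(1-s)\,ds\\
+(1-\eta)\frac{\theta\rho}2\,\frac{n\Delta}\Omega-o(1).
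\end{multline*}
Let $L\to\infty$, then $M\to\infty$, then $k\to\infty$. For the last
assertion, the walks with $\kappa I\le\varphi N/2$ have total weight at most
$e^{\varphi N/2}$.
\end{proof}

\section{The collapsed phase}\label{sec:col}

Let $d\ge3$ and $b=\lceil L/2\rceil$, and assume $b^d\ge4\cdot5^d$. Put
$\beta=\kappa/2$, which will be large. Constants now depend on $d$ and $L$,
but not on $\beta$ unless indicated.

For $V\subset\ZZ^d$ let $\En(V)$ count the pairs $v\sim v'$ with $v\in V$
and $v'\notin V$. A self-avoiding walk with vertex set $V$ has
$I=\frac12(\Omega|V|-\En(V))-(|V|-1)$. Give it the weight
$y^{|V|}e^{-\beta\En(V)}$, and let $\mathcal Z_n(y)$ be the total weight of
walks from $0$ with $n$ vertices. Then
\begin{equation}\label{convert}
Z_N=y^{-1}e^{\theta/2}\mu^N\mathcal Z_{N+1}(y),\qquad
\mu=\frac{e^{\theta/2-\kappa}}{\Omega y}.
\end{equation}
We always take $y\in[y_0,1]$, where $y_0=1/2\Omega$.

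The plan is to find the value of $y$ at which the dense phase and the vacuum
coexist. The notion of stability used for this is modelled on Zahradn\'\i
k's form of Pirogov--Sinai theory~\cite{Z}. We have no expansion for the
dense phase, and use an entropy inequality in its place.

\subsection{Fillings}

Partition $\ZZ^d$ into \emph{blocks} of side $b$. The distance between
blocks is the $\ell^\infty$ distance between their labels. Distinct vertices
in blocks at distance at most one are adjacent, and adjacent vertices lie in
blocks at distance at most two. A \emph{region} $S$ is a union of blocks.
Let $\|S\|$ be its number of blocks, and $\partial S$ the union of the
blocks at distance one from it. Connectivity of regions refers to blocks at
distance one.

A \emph{filling} of $S$ is a finite union $F$ of disjoint self-avoiding
paths of positive length, such that every edge meets $S$ and no path ends in
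$S$. The empty filling is allowed. For finite $S$ put
\[
w_S(F)=y^{|V(F)\cap S|}e^{-\beta\En(V(F)\cup S^c)},\qquad
\Xi(S)=\sum_Fw_S(F).
\]
Fillings of regions at distance at least five are disjoint, and their
weights multiply.

\begin{lemma}\label{lem:glue}
Let $\Sigma$ be a finite connected region and $F$ a filling of $\Sigma^c$.
There is a self-avoiding cycle with vertex set $\Sigma\cup V(F)$ that has an
edge inside a prescribed block of $\Sigma$. It differs from $F$ only in
edges within distance two of $\Sigma$. In particular the map from fillings
to cycles is at most $C^{\|\Sigma\|}$-to-one.
\end{lemma}

\begin{proof}
Suppose a block outside $\Sigma$ is joined to $\Sigma$ by three edges of
$F$. Orient the paths. Two of these edges both enter or both leave the
block; let $v,v'$ be their endpoints in it. After deleting these two edges,
$v$ and $v'$ lie in different components. Add the edge $vv'$, and discard
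isolated vertices of $\Sigma$. The result is again a filling. Repeating
this, we may assume that $F$ uses at most $2\cdot5^d$ vertices in each block
of $\Sigma$.

Take a spanning tree of the blocks of $\Sigma$, rooted at the prescribed
block, and treat children before parents. Each child will pass at most two
path ends to its parent. In a block $B$, attach each end received to its own
unused vertex of $B$. At least three vertices remain unused; regard them as
one-point paths. While two different paths have an end in $B$, join them.
The ends left in $B$ then belong to a single path, and are passed on. At the
root a single path remains, and we close it.
\end{proof}

\subsection{Contours}

Let $V$ be nonempty and connected for $\sim$. A block is \emph{full} if all
blocks within distance ten of it are contained in $V$, \emph{empty} if they
are all disjoint from $V$, and \emph{bad} otherwise. A \emph{contour} is a
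component of the bad blocks.

The blocks that are not empty form a connected region. So each component of
the empty blocks has a connected complement. Its boundary is then connected,
by the unicoherence of $\mathbb R^d$ applied to unions of closed cubes, and
hence lies in a single contour. For a contour $\gamma$, let $S_0$ be the
union of the empty components adjacent to it, and let
$S_1=(\gamma\cup S_0)^c$. Both are unions of components of $\gamma^c$. The
blocks of $S_1$ adjacent to $\gamma$ are full, so $S_0$ and $S_1$ are at
distance more than twenty.

Consider a pair counted by $\En(V)$. The blocks within distance ten of both
its points form a box of bad blocks, which contains all blocks within
distance eight of either point. Every bad block belongs to such a box. No
point of $S_1\setminus V$ is adjacent to $S_1^c$, and therefore
\begin{equation}\label{peierls}
\En(V)\ge\En(V\cup S_1^c)+c\|\gamma\| .
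\end{equation}
There are at most $C^n$ pairs $(\gamma,S_0)$ with $\|\gamma\|=n$ such that
$\gamma$ contains or surrounds a given point.

\subsection{The point of coexistence}

Let $Q$ be a large cube of blocks. Its \emph{frame} consists of its blocks
within distance twenty of $Q^c$. Let $\Phi(Q)$ be the sum of
$y^{|V|}e^{-\beta\En(V\cup Q^c)}$ over the self-avoiding cycles in $Q$ whose
vertex set $V$ contains the frame. Let $\nu_Q$ be the corresponding
probability measure, and put
\[
p(y)=\limsup_{\|Q\|\to\infty}\|Q\|^{-1}\log\Phi(Q).
\]
Call $y$ \emph{stable} if $\Xi(S)\ge e^{-\|\partial S\|}$ for every finite
region $S$.

\begin{lemma}\label{lem:stable}
Let $\beta$ be large and $y$ stable. Then:
\begin{enumerate}
\item[(i)] $\nu_Q(x\notin V)\le e^{-c\beta}$ for $x\in Q$;
\item[(ii)] the cycles with $|V|\ge|Q|/2$ contribute at least
$\exp(-C\|Q\|^{1-1/d})$ to $\Phi(Q)$;
\item[(iii)] $\log\Xi(S)\ge p(y)\|S\|-\|\partial S\|$ for every finite
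region $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Use the contours of $V\cup Q^c$, and consider the cycles having a given
pair $(\gamma,S_0)$. Such a cycle has an edge inside $\gamma$, so its edges
meeting $S_1$ form a filling of $S_1$. Add any filling $F_0$ of $S_0$, and
apply Lemma~\ref{lem:glue} with $\Sigma=\gamma$. By \eqref{peierls}, the
weight is multiplied by at least
$C^{-\|\gamma\|}e^{c\beta\|\gamma\|}w_{S_0}(F_0)$. The map from the cycle
and $F_0$ to the new cycle is at most $C^{\|\gamma\|}$-to-one. Hence
\[
\nu_Q(\gamma,S_0)\,\Xi(S_0)\le C^{\|\gamma\|}e^{-c\beta\|\gamma\|}.
\]
Stability gives $\Xi(S_0)\ge e^{-\|\gamma\|}$. A vacant point lies in
$\gamma\cup S_0$ for some contour, and summing over contours proves (i).

(ii) Apply Lemma~\ref{lem:glue} with $\Sigma$ the frame, and stability to
$Q\setminus\Sigma$. This gives $\Phi(Q)\ge\exp(-C\|Q\|^{1-1/d})$. By (i) and
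Markov's inequality, $\nu_Q(|V|\ge|Q|/2)\ge\frac12$.

(iii) Under $\nu_Q$, let $\xi_v$ be the set of edges of the cycle at $v$,
and let $h$ denote Shannon entropy. For $v\in Q$ put
\[
g_v=\1_{v\in V}\log y-\beta\1_{v\notin V}\#\{v'\in V:v'\sim v\},
\]
and put $g_v=0$ off $Q$. Then $\log\Phi(Q)=h(\xi)+\sum_v\EE g_v$.

Let $S'$ be a translate of $S$ by a block vector, contained in $Q$ and
disjoint from the frame. The variables $\xi_{S'}$ are equivalent to a
filling $F$ of $S'$. Each vacant point of $S'$ adjacent to its complement
lowers $\log w_{S'}(F)$ by at most $\beta\Omega$, relative to
$\sum_{v\in S'}g_v$. By (i) the expected loss is at most
$C\beta e^{-c\beta}\|\partial S\|\le\|\partial S\|$. The Gibbs variational
inequality gives
\[
\log\Xi(S)\ge h(\xi_{S'})+\sum_{v\in S'}\EE g_v-\|\partial S\| .
\]
We use Shearer's inequality~\cite{CGFS}: if a family of sets covers every
index $k$ times, the sum of the marginal entropies is at least $k$ times the
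joint entropy. The block translates of $S$ that meet $Q$ cover each point of
$Q$ exactly $\|S\|$ times. All but $o(\|Q\|)$ of them are of the kind just
considered, and each of the others contributes a bounded amount. Sum over
the translates, divide by $\|Q\|$, and let $Q$ grow.
\end{proof}

The value $y=1$ is stable, as one sees by restricting to $S$ a cycle that
covers a large cube. The value $y_0$ is not stable. Indeed, at $y_0$ the
cycles in (ii) have total weight at most $2|Q|2^{-|Q|/2}$. Stability is a
closed condition, so there is a least stable value $y_*\in(y_0,1]$.

We claim that $p(y_*)\le0$. Otherwise (iii), together with
$\Xi_y(S)\ge(y/y_*)^{|S|}\Xi_{y_*}(S)$ for $y\le y_*$, would show that
values slightly below $y_*$ are stable. From now on $y=y_*$.

\begin{lemma}\label{lem:upper}
Let $S$ be a finite region, and $\Gamma\supset\partial S$ a finite connected
region disjoint from $S$. Then $\Xi(S)\le C^{\|\Gamma\|}$.
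\end{lemma}

\begin{proof}
Let $\Gamma'$ consist of the blocks outside $S$ within distance five of
$\Gamma$. It is connected, because a chain of blocks must meet $\Gamma$
before it enters $S$. The diameter of $S\cup\Gamma$ is at most $\|\Gamma\|$.
Place $M^d$ translates of $S\cup\Gamma'$ periodically, with period
$\ell=\|\Gamma\|+40$, and surround them by the frame of a cube $Q$.

Join the translates of $\Gamma'$ to each other and to the frame by chains of
blocks. Each chain leaves from an extreme block of $\Gamma'$ and then
follows the walls of the period cells. This avoids the translates of $S$,
and uses at most $C\ell$ blocks per translate. Let $\Sigma$ be the union of
the frame, the chains and the translates of $\Gamma'$. Let $S'$ be what
remains of $Q$ after removing $\Sigma$ and the translates of $S$. By
Lemma~\ref{lem:glue} and stability,
\[
\Phi(Q)\ge C^{-\|\Sigma\|}\,\Xi(S)^{M^d}\,\Xi(S')
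\ge(eC)^{-\|\Sigma\|}\,\Xi(S)^{M^d}.
\]
Here $\|\Sigma\|\le C\ell M^d+O_\ell(M^{d-1})$. Let $M\to\infty$ and use
$p(y_*)\le0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:col}}

\paragraph{Upper bound.} For a walk from $0$, let $\gamma$ be the contour
bounding the infinite empty component, and let $\bar V\supset V$ be the
complement of that component. Every lattice line that leaves $\bar V$ does
so from a point of $\gamma$. The Loomis--Whitney inequality~\cite{LW} states
that $|X|^{d-1}\le\prod_i|\pi_iX|$ for finite $X\subset\ZZ^d$, where $\pi_i$
are the coordinate projections. It gives
\begin{equation}\label{iso}
|\bar V|\le C\|\gamma\|^{d/(d-1)} .
\end{equation}
Also, every block of $S_1$ is within distance $C\|\gamma\|^{1/(d-1)}$ of
$\gamma$, since every line through a cube in $S_1$ meets $\gamma$.

Join each endpoint of the walk that lies in $S_1$ to $\gamma$ by a shortest
chain of blocks. Let $\Gamma$ be $\gamma$ together with these chains, and
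let $S=S_1\setminus\Gamma$. The edges meeting $S$ form a filling $F$ of $S$,
and the other edges lie in $\Gamma$. By \eqref{peierls}, the weight of the
walk is at most
\[
w_S(F)\exp\big(-c\beta\|\gamma\|+C\beta\|\gamma\|^{1/(d-1)}\big).
\]
For $\|\gamma\|=j$ there are at most $C^j$ choices of $\Gamma$, $S$ and the
edges in $\Gamma$. Apply Lemma~\ref{lem:upper}. Since $d\ge3$ and $\beta$ is
large, we obtain
\begin{equation}\label{tail}
\sum_{\omega:\ \|\gamma\|=j}y_*^{|V|}e^{-\beta\En(V)}\le C_\beta e^{-j}.
\end{equation}
With \eqref{iso} this gives
$\mathcal Z_n(y_*)\le C_\beta e^{-cn^{1-1/d}}$.

\paragraph{Lower bound.} Let $n$ be large. Take $Q$ with $2n<|Q|\le Cn$, and
put $s=n^{1-1/d}$. Let $\Sigma_h$ consist of the blocks of $Q$ at heights
$h$ and $h+1$. Let $Q_h^-$ and $Q_h^+$ be the parts of $Q$ below and above
it. For every cycle with $|V|\ge|Q|/2$ there is an $h$, with both parts
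nonempty, such that
\[
n-Cs\le|V\cap Q_h^-|+|\Sigma_h|\le n .
\]
By Lemma~\ref{lem:stable}(ii), for some $h$ these cycles have total weight
at least $e^{-Cs}$.

Such a cycle is determined by its fillings $F^\pm$ of $Q_h^\pm$ and its
edges in $\Sigma_h$. With $V^-=V\cap Q_h^-$, its weight is at most
\[
e^{C\beta s}\,y_*^{|V^-|}e^{-\beta\En(V^-)}\,w_{Q_h^+}(F^+).
\]
Lemma~\ref{lem:upper} gives $\Xi(Q_h^+)\le C^s$. So the sum of
$y_*^{|V^-|}e^{-\beta\En(V^-)}$ over the fillings $F^-$ that occur is at
least $e^{-C\beta s}$.

Apply Lemma~\ref{lem:glue} to $F^-$ and $\Sigma_h$, with the prescribed
block at height $h+1$. Open the cycle at an edge in that block. Append a
vertical tail of at most $Cs$ vertices, so that there are exactly $n$
vertices, and translate the other end to $0$. The weight changes by at most
a factor $e^{C\beta s}$, and the map is at most $C^s|Q|$-to-one. Hence
$\mathcal Z_n(y_*)\ge e^{-C\beta s}$. By \eqref{convert}, both bounds on
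$Z_N$ follow, after adjusting the constants for small $N$.

\paragraph{Concentration.} Let $n=N+1$. By \eqref{tail} and the lower bound,
$\|\gamma\|\le C_\beta s$ except with probability $C_\beta e^{-s}$. On this
event $|\bar V|\le C_\beta n$, by \eqref{iso}. Partition $\ZZ^d$ into cubes
$\Lambda$ of side $\ell=\lceil N^{1/d}\rceil$. A line of $\Lambda$ that
meets $V$ either lies in $\bar V$ or meets $\gamma$. The Loomis--Whitney
inequality therefore gives
\[
|V\cap\Lambda|^{1-1/d}\le|\gamma\cap\Lambda|+|\bar V\cap\Lambda|/\ell .
\]
Multiply by $|V\cap\Lambda|^{1/d}$ and sum over $\Lambda$. We get
$n\le C_\beta s\max_\Lambda|V\cap\Lambda|^{1/d}$, so some cube contains at
least $c_\beta n$ vertices of the walk.\qed

\end{document}
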